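# Erdős's conjecture on distances from a vertex of a convex polygon holds for large n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured in 1946 that every convex $n$-gon has a vertex with at least $\lfloor n/2\rfloor$ distinct distances to the other vertices. We prove this for all sufficiently large $n$. The previous best bound was about $0.3612\,n$. For large $n$ we also prove Fishburn's stronger conjecture that the numbers of distinct distances from the vertices sum to at least $\binom n2$, and we determine the equality cases. The main tool is a structure theorem for isosceles triangles, one case of which uses the bisector-energy bound of Lund, Sheffer and de Zeeuw.

## 1. Introduction

A *convex $n$-gon* is a set $P$ of $n$ points in strictly convex position in the plane, which we identify with $\mathbb C$. For $p\in P$, let $d_P(p)$ be the number of distinct distances from $p$ to the other points of $P$. Put
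$$\Sigma(P)=\sum_{p\in P}d_P(p).$$

Erdős [9] conjectured that $\max_p d_P(p)\ge\lfloor n/2\rfloor$, which the regular polygon attains. Fishburn conjectured the stronger inequality $\Sigma(P)\ge\binom n2$; see [4, Problems 93 and 982]. The known lower bounds for $\max_p d_P(p)$ are:

| Bound | Source |
|---|---|
| $\lceil n/3\rceil$ | Moser, 1952 [15] |
| $\lfloor n/3\rfloor+1$ | Erdős and Fishburn, 1994 [10] |
| $\lceil(13n-6)/36\rceil$ | Dumitrescu, 2006 [5] |
| $(\frac{13}{36}+\frac1{22701})n-O(1)$ | Nivasch, Pach, Pinchasi and Zerbib, 2013 [16] |

The last two refine Szemerédi's count of isosceles triangles. As shown in [16], a bound on the total number of such triangles cannot by itself give more than $5n/12$.

Altman [2] proved that the *total* number of distances in a convex $n$-gon is at least $\lfloor n/2\rfloor$. See [1] for recent work on the total number when one assumes only that no three points are collinear. The recent pinned bound $n^{1-\varepsilon}$ for arbitrary planar sets [17] is sublinear, so it does not bear on the present problem.

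For even $N\ge6$ and $1\le\rho<1/\cos(2\pi/N)$, let $Q_N(\rho)$ be the convex $N$-gon with vertices $r_je^{2\pi ij/N}$, where $r_j$ is alternately $1$ and $\rho$. A *model polygon* is a similar copy of a regular polygon or of some $Q_N(\rho)$.

**Theorem 1.** There is an $n_0$ such that every convex $n$-gon $P$ with $n\ge n_0$ satisfies
$$\Sigma(P)\ge\binom n2 .$$
In particular, some vertex has $d_P(p)\ge\lfloor n/2\rfloor$.

For each $n\ge n_0$, exactly one polygon up to similarity has $\Sigma(P)=\binom n2$. For odd $n$ it is the regular polygon. For even $n$ it is $Q_n(\rho)$, where $\rho$ is the positive root of
$$\rho^2+2\rho\cos\tfrac{2\pi}n=3\quad(n\equiv0\bmod 4),\qquad \left(1+2\cos\tfrac{2\pi}n\right)\rho^2-2\rho=1\quad(n\equiv2\bmod4).$$

**Theorem 2 (stability).** For every $\varepsilon>0$ there is a $\delta>0$ such that, for large $n$, every convex $n$-gon with $\Sigma(P)\le(\frac12+\delta)n^2$ satisfies $|P\triangle Q|\le\varepsilon n$ for some model polygon $Q$.

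We do not compute $n_0$, and we do not settle the conjectures for $n<n_0$.

### The structure theorem

Label $P$ counterclockwise as $v_1,\dots,v_n$. An *isosceles triple* is a triple $(p,a,b)$ of distinct vertices with $|pa|=|pb|$. A set $T$ of isosceles triples is *monotone* if, for every $b$, the set $\{(r,s):(v_r,v_s,b)\in T\}$ is the graph of a strictly monotone partial function.

A *limaçon* is a set $\Lambda=\{O+\alpha x^2+\gamma x:|x|=1\}$, where $O,\alpha,\gamma\in\mathbb C$ and $\alpha\gamma\ne0$. A triple $(p,a,b)$ is *special for $\Lambda$* if
$$a=O+\alpha x^2+\gamma x,\qquad b=O+\alpha y^2+\gamma y,\qquad p=O-\alpha xy$$
for some $x,y$ of modulus $1$. Then $|pa|=|\alpha(x+y)+\gamma|=|pb|$, and $p$ lies on the *base circle* $|p-O|=|\alpha|$. An isosceles triple is *special for a circle* if $a$ and $b$ lie on that circle. Below, *curve* means circle or limaçon unless stated otherwise.

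**Theorem 3.** For every $\delta>0$ there is a $\delta'>0$ with the following property. For large $n$, every monotone set of at least $\delta n^2$ isosceles triples in a convex $n$-gon contains a triple that is special for a curve through at least $\delta'n$ vertices.

Lund, Sheffer and de Zeeuw [12] treat coincidences between perpendicular bisectors as an algebraic incidence graph on tuples of points. They show that its large complete bipartite subgraphs come from lines and circles, the orbits of one-parameter groups of isometries.

We consider a similar graph for three isosceles triples that share a base vertex. Convexity leaves only $O(n)$ relevant tuples, so the incidence graph is dense. It then acquires a one-parameter group of *linear* symmetries, whose orbits we classify. The energy bound of [12] handles the degenerate case.

Restricting to nearby points is a device used in [8, 19]. Extracting a group from many incidences follows the philosophy of [7]. The passage from stability to an exact result is in the spirit of [11].

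## 2. Preliminaries

We argue with sequences of polygons with $n\to\infty$ and pass to subsequences freely. The notation $f\gg g$ means $f\ge cg$ for some $c>0$ independent of $n$. A bipartite graph on $[n]\times[n]$ is *dense* if it has $\gg n^2$ edges. Repeatedly deleting vertices of small degree gives a dense subgraph of minimum degree $\gg n$.

We use two elementary consequences of strict convexity.

**(F1)** The bisector of two vertices $a,b$ meets each of the two boundary arcs from $a$ to $b$ exactly once. So a base $ab$ has at most two apexes in $P$, and two apexes lie on opposite sides of $ab$.

**(F2)** A nonzero vector is a difference of two vertices in at most two ways.

We quote the following results.

**(A) Bisector energy** [12, Theorem 2.1]. If no line or circle contains $M$ points of an $n$-point planar set, then the number of quadruples $(a,b,c,d)$ for which $ab$ and $cd$ have the same bisector is $O_\varepsilon(M^{2/5}n^{12/5+\varepsilon}+Mn^2)$. In particular, $\gg n^3$ such quadruples force $\gg n$ points on a line or circle.

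**(B) Rich lines** (Elekes [6]; see [18]). Let $P\subset\mathbb C$ have $n$ points. If $\gg n$ lines of finite nonzero slope each contain $\gg n$ points of $P\times P$, then $\gg n$ of them are parallel or concurrent.

The complex case is deduced as follows. View the lines as affine maps. By Cauchy–Schwarz, $\gg n^2$ pairs $(g,h)$ give a line $g^{-1}h$ with $\gg n$ points of $P\times P$. By the complex Szemerédi–Trotter theorem [20], there are only $O(n)$ such lines. So $g^{-1}h=g'^{-1}h'$ has $\gg n^3$ solutions. By [18, Theorem 2.1], it has $O(M^{1/2}n^{5/2}+Mn^2)$ solutions if at most $M$ of the lines are parallel or concurrent.

**(C) Roots of unity** [3]. Let $F(u,v)$ be a complex Laurent polynomial whose Newton polygon has area $V>0$. Either $F$ has at most $22V$ zeros in roots of unity, or $F(u_0\tau^k,v_0\tau^l)$ vanishes identically in $\tau$ for some roots of unity $u_0,v_0$ and integers $(k,l)\ne(0,0)$.

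**(D) Real algebraic groups.** The number of connected components of a real algebraic set is bounded in terms of the ambient dimension and the maximum degree of its equations [13]. A real linear algebraic group of positive dimension contains a nontrivial one-parameter subgroup that is unipotent, diagonalizable over $\mathbb R$, or $2\pi$-periodic. This follows from the real Jordan decomposition [14, §4.3], since a nontrivial compact torus contains a circle.

**Lemma 4.** Two distinct curves share at most $16$ points. The parametrization of a limaçon is unique up to $x\mapsto\theta x$ with $|\theta|=1$. Every point of a limaçon has a unique parameter, with at most one exception, which we call the node.

*Proof.* Normalize to $O=0$, $\alpha=1$, $\gamma=c>0$. Complexify the coordinates $(a,\bar a)$ to
$$z=x^2+cx,\qquad w=x^{-2}+cx^{-1}.$$
Then $(zw-1)x=c(z+1)$, which determines $x$ unless $z=-1$. So we have a birational parametrization of an irreducible algebraic curve of degree at most $4$. It is not a circle, because $z$ has degree $2$ on it. Bézout's theorem gives the first claim.

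Two such parametrizations of the same limaçon differ by a Möbius map preserving the pole of $z$ and the pole of $w$. This map is $x\mapsto\theta x$, and comparing leading coefficients of $z$ and $w$ gives $|\theta|=1$. ∎

Thus, in a special triple for a given limaçon, $p$ and $a$ determine $b$ unless $a$ is the node.

## 3. A functional equation

**Lemma 5.** Let $a,b:\mathbb R\to\mathbb C$, with $a$ nonconstant and $a(0)\neq b(0)$. Let $p$ be a nonconstant real-analytic $\mathbb C$-valued function near $0$. Suppose that
$$|a(t)-p(z)|=|b(t+z)-p(z)|\tag{1}$$
for all real $t$ and all small real $z$. Put
$$\omega=\frac{b(0)-p(0)}{a(0)-p(0)},$$
so that $|\omega|=1$ and $\omega\ne1$.

1. The functions $a,b$ are not both linear combinations of real exponentials $e^{\lambda t}$.
2. If $a,b$ are polynomials, then $a(t)=a(0)+tu$ for some $u\neq0$. Moreover, either $b(0)\in a(\mathbb R)$ or $p'(0)=u\omega/(1-\omega)$.
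3. If $a,b$ are trigonometric polynomials, then either $a(\mathbb R)$ is a curve for which $(p(0),a(0),b(0))$ is special, or $\omega$ is one of at most two numbers determined by the function $p$.

*Proof of 1.* Reversing time if necessary, $|a(t)|\sim Ce^{\lambda t}$ as $t\to\infty$, with $C,\lambda>0$. By (1), $|b(t+z)|\sim Ce^{\lambda t}$ for every small $z$. This forces $e^{\lambda z}=1$, a contradiction.

*Proof of 2.* By (1), $a$ and $b$ have the same degree $d\ge1$, and their leading coefficients have equal modulus. Also,
$$|a(t)|^2-|b(t+z)|^2=2p(z)\cdot(a(t)-b(t+z))$$
has degree at most $d$ in $t$. The coefficient of $t^{2d-1}$ on the left is a nonconstant function of $z$. Hence $d=1$.

After a direct similarity, $a(t)=a(0)+t$ and $b(t)=b(0)+tv$ with $|v|=1$. By (1), $a(0)-p(z)$ equals either $z+(b(0)-p(z))/v$ or its conjugate. By analyticity, one of these alternatives holds for all $z$.

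In the first case, setting $z=0$ gives $v=\omega$, and differentiating gives $p'=\omega/(1-\omega)$.

In the second case, differentiating gives $v\bar p'-p'=1$. Conjugating and multiplying by $v$ shows that $v=-1$. Then $a(0)+\overline{b(0)}$ is real, so $b(0)\in a(\mathbb R)$.

*Proof of 3.* The function $b$ is nonconstant, since otherwise $a(\mathbb R)$ would lie on two circles with different centres. Let $a_j,b_j,A_j,B_j$ be the Fourier coefficients of $a,b,|a|^2,|b|^2$. With $p=p(z)$, equation (1) says that, for every $j$,
$$A_j-\bar p\,a_j-p\,\overline{a_{-j}}=e^{ijz}\left(B_j-\bar p\,b_j-p\,\overline{b_{-j}}\right).\tag{2}$$

**Case I: $a_0=b_0$.** Translate so that both are $0$. Call $a$ *positive*, *negative* or *mixed* according to the signs of its frequencies, and likewise $b$.

For $p\ne0$, the top frequency $m$ of $|a(t)-p|^2$ does not depend on $p$. Its coefficient is a nonzero constant times $\bar p$, $p$ or $1$, for the three types respectively. The same holds for $b$, with the same $m$. By (2) at $j=m$, the types of $a$ and $b$ differ.

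Suppose one of them is mixed. By symmetry and conjugation, assume $a$ is mixed and $b$ is positive. Then (2) at $j=m$ gives $p=\kappa e^{imz}$ with $\kappa\neq0$. Take a positive frequency $j$ of $a$, so $0<j<m$. In (2), the term $\bar p\,a_j$ is the only one of frequency $-m$ in $z$. This is a contradiction.

After conjugating if necessary, $a$ is therefore positive and $b$ is negative. Write $c_j=\overline{b_{-j}}$. By (2) at $j=m$, we can rotate the plane so that $a_m=c_m$ and $p=\rho(z)e^{-imz/2}$ with $\rho$ real. With $w=e^{iz/2}$, equation (2) becomes
$$\rho\,(a_jw^{m-j}-c_jw^{j-m})=A_jw^{-j}-B_jw^j\qquad(0<j<m).\tag{3}$$
If $a_j=c_j=0$ for all $0<j<m$, then $a$ and $b$ trace the same circle and we are done.

Otherwise take such a $j$ with $(a_j,c_j)\ne(0,0)$. Then $(A_j,B_j)\ne(0,0)$, and $\rho$ is a rational function of $w$ that is real on the unit circle. Its pole orders at $\infty$ and $0$ are therefore equal, counting zeros negatively. Each order has the form $\epsilon j-\epsilon'(m-j)$ with $\epsilon,\epsilon'=\pm1$. At $\infty$, the signs are positive exactly when $B_j$ and $a_j$, respectively, are nonzero. At $0$ the same holds with $A_j$ and $c_j$.

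If the two sign pairs agree, then all signs are positive. If they differ, equality of the orders forces both signs to differ, so the order is $0$ and $m=2j$. In either case the order equals $2j-m$. Hence $j$ is unique.

It follows that $(A_{m-j},B_{m-j})=a_m(\bar a_j,\bar c_j)\ne(0,0)$. By (3) and uniqueness, $m-j=j$. Now (3) reads
$$\rho\,(a_jw^j-c_jw^{-j})=a_m(\bar a_jw^{-j}-\bar c_jw^j).$$
The two brackets are conjugate. So $\rho$ is a constant of modulus $|a_m|$, and $\rho a_j=-a_m\bar c_j\neq0$.

Thus $a(\mathbb R)$ is the limaçon with $\alpha=a_m$ and $\gamma=a_j$. The triple $(p(0),a(0),b(0))$ is special for it, with $x=1$ and $y=-\rho/a_m$.

**Case II: $a_0\ne b_0$.** By (2) at $j=0$, the point $p(z)$ moves on a line. Make it the real axis by a direct isometry. Let $\xi_j,\eta_j$ be the Fourier coefficients of $2\operatorname{Re}a$ and $2\operatorname{Re}b$. For each $j>0$ with $(A_j,B_j,\xi_j,\eta_j)\ne0$, equation (2) gives
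$$e^{ijz}=\frac{A_j-p\,\xi_j}{B_j-p\,\eta_j}.$$
Such a $j$ exists because $a$ is nonconstant. It is unique, because $e^{ijz}$ and $e^{ij'z}$ are not related by a Möbius map when $0<j<j'$. The displayed Möbius map sends the extended real line to the unit circle, so $\xi_j\eta_j\ne0$.

Therefore $(\operatorname{Im}a)^2=|a|^2-(\operatorname{Re}a)^2$ has period $2\pi/j$ and top frequency $2j$. So $\operatorname{Im}a$ has top frequency $j$, and a shift by $2\pi/j$ multiplies it by $\pm1$. The top coefficient shows that the sign is $+$. Thus $a$ has only the frequencies $0,\pm j$, and $a_j\overline{a_{-j}}=A_{2j}=0$. The same holds for $b$. Changing the sign of $j$ if needed,
$$a(t)=a_0+\alpha e^{ijt},\qquad b(t)=b_0+\beta e^{\pm ijt}.$$

By (1), the pairs $\{|\alpha|^2,|a_0-p|^2\}$ and $\{|\beta|^2,|b_0-p|^2\}$ have the same sum and product. Since $p$ varies, $|\alpha|=|\beta|$ and $b_0=\bar a_0$.

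With the minus sign in $b$, equation (2) would give $\alpha=e^{ijz}\bar\beta$, which is impossible. With the plus sign it gives $\alpha(b_0-p)=e^{ijz}\beta(a_0-p)$. Hence $\omega=\beta/\alpha$ and
$$p(z)=a_0+\frac{b_0-a_0}{1-\omega e^{ijz}}.$$
The poles of the meromorphic continuation of $p$ determine $|j|$ and the set $\{\omega,\bar\omega\}$. ∎

## 4. Proof of Theorem 3

**Lemma 6 (runs).** Let $T$ be monotone with $|T|\gg n^2$, and fix $k$. There are integer pairs $(d_j,e_j)$, $1\le j\le k$, such that $\gg n^2$ triples $(v_r,v_s,b)$ satisfy
$$(v_{r+d_j},v_{s+e_j},b)\in T\quad\text{for all }j.$$
Here $d_1=e_1=0$, the $d_j$ are distinct, and the $e_j$ are distinct.

*Proof.* Let $|T|\ge cn^2$. For each $b$, list its pairs $(r,s)$ in order and consider runs of $k$ consecutive pairs. There are at least $cn^2-kn$ runs in total. By monotonicity, their spans in the two coordinates sum to at most $2kn^2$. So $\gg n^2$ runs have both spans at most $8k/c$. These have $O(1)$ possible shapes, and we take the most frequent one. ∎

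**Lemma 7 (saturation).** Let $E$ be a dense bipartite graph whose vertices are labelled by vectors of bounded dimension. Along a subsequence, $E$ has a dense subgraph with sides $X,Y$ and minimum degree $\gg n$ with the following property. If a polynomial of degree at most $3$ vanishes at the labels of $\gg n$ vertices of $X$, then for large $n$ it vanishes at all labels of $X$. The same holds for $Y$.

*Proof.* For a subgraph, consider the two spaces of polynomials of degree at most $3$ vanishing on its respective sides. Among all dense subgraphs, along subsequences on which the dimensions of these spaces are constant, maximize the sum of the dimensions. Then delete vertices of small degree. Any $\gg n$ vertices on one side now support a dense subgraph, so maximality gives the claim. ∎

We call such a subgraph *saturated*. If a polynomial of degree at most $3$ in each of the two labels vanishes on the edges of a saturated graph, then it vanishes on $X\times Y$. To see this, apply the lemma to the neighbourhood of each vertex of $X$.

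Now let $T$ be monotone with $|T|\gg n^2$. It suffices to find, along a subsequence, a triple of $T$ that is special for a curve through $\gg n$ vertices.

### Step 1. The incidence graph

Lemma 6 with $k=3$ gives points $p_{r,i}=v_{r+d_i}$ and $a_{s,i}=v_{s+e_i}$, a dense graph $E$, and vertices $b(r,s)$ such that
$$(p_{r,i},a_{s,i},b(r,s))\in T\qquad\text{for }(r,s)\in E,\ i=1,2,3.$$
The pair $(r,s)$ does determine $b$, because the three points $p_{r,i}$ are not collinear.

Lift each point $a$ to $\hat a=(a,|a|^2)$ on the paraboloid in $\mathbb R^3$, and put $\ell_p(x,h)=h-2p\cdot x$. Then $|pa|=|pb|$ is equivalent to $\ell_p(\hat a)=\ell_p(\hat b)$. Three noncollinear points $p$ give independent linear forms $\ell_p$.

Let $y_s=(\hat a_{s,1},\hat a_{s,2},\hat a_{s,3})\in\mathbb R^9$, and let $\pi_i:\mathbb R^9\to\mathbb R^3$ be the three projections. Define linear maps $\varphi_r:\mathbb R^9\to\mathbb R^3$ by
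$$\ell_{p_{r,i}}\circ(\varphi_r-\pi_i)=0\qquad(i=1,2,3).\tag{4}$$
Then $\varphi_ry_s=\widehat{b(r,s)}$ on $E$. Replace $E$ by a saturated subgraph for the labels $\varphi_r,y_s$, with sides $X,Y$.

Let $L$ be the span of $\{y_s:s\in Y\}$, and restrict all linear maps to $L$. Let $I_Y$ be the space of polynomials of degree at most $3$ on $L$ that vanish at every $y_s$, $s\in Y$. Let $I_X$ be the corresponding space on $\operatorname{Hom}(L,\mathbb R^3)$ for the $\varphi_r$, $r\in X$. Write $\mathcal Y$ and $\mathcal X$ for their common zero sets. For all $\varphi\in\mathcal X$ and $y\in\mathcal Y$,
$$\pi_iy\text{ and }\varphi y\text{ lie on the paraboloid},\qquad \operatorname{rank}(\varphi-\pi_i)\le2.\tag{5}$$
Indeed, these conditions hold on the edges of $E$, and they are given by equations of degree at most $3$ in each argument.

### Step 2. A continuous symmetry group

Let $G$ consist of those $g\in GL(L)$ for which the substitution $y\mapsto gy$ preserves $I_Y$ and the substitution $\varphi\mapsto\varphi g$ preserves $I_X$. This group preserves $\mathcal Y$ and $\mathcal X$. It is defined in $GL(L)$ by equations of degree at most $3$, and $\dim L\le9$. By (D), it has at most $k_0$ components, where $k_0$ is an absolute constant.

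Apply Lemma 6 with $k=k_0+1$ to the monotone set $\{(v_r,v_s,b(r,s)):(r,s)\in E\}$. We obtain new offsets $(d'_j,e'_j)$ and a dense graph $E'\subset E$. For $(r,s)\in E'$ and every $j$, we have $(r+d'_j,s+e'_j)\in E$ and
$$\varphi_{r+d'_j}\,y_{s+e'_j}=\varphi_r\,y_s.\tag{6}$$
Saturate $E'$ for the labels $(\varphi_{r+d'_j})_j$ and $(y_{s+e'_j})_j$, and call its sides $X',Y'$. Then (6) holds on all of $X'\times Y'$.

Fix $j$, and consider the span of the pairs $(y_s,y_{s+e'_j})$, $s\in Y'$, in $L\times L$. It projects onto both factors, because $E$ is saturated.

Suppose it contains $(0,y)$. By (6), $\varphi_{r+d'_j}y=0$ for all $r\in X'$. By (4), each $\pi_iy$ is annihilated by $\ell_p$ for three noncollinear points $p$. So $y=0$.

The span is therefore the graph of some $g_j\in GL(L)$, and
$$g_jy_s=y_{s+e'_j}\quad(s\in Y'),\qquad \varphi_{r+d'_j}\,g_j=\varphi_r\quad(r\in X').$$
If $f\in I_Y$, then $f\circ g_j$ vanishes at $y_s$ for $\gg n$ indices $s\in Y$, so it belongs to $I_Y$. The same argument applies to $I_X$. Hence $g_j\in G$.

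The $g_j$ are distinct because the $e'_j$ are. So $G$ has more elements than components, and $\dim G>0$. Choose a one-parameter subgroup $g_t=e^{t\xi}$ as in (D).

By saturation, $\xi y_s=0$ for only $o(n)$ indices $s\in Y$. So for some $i$, the function $t\mapsto\pi_ig_ty_s$ is nonconstant on the edges of a dense subgraph. Fix this $i$ and write $\pi,p_r,a_s$ for $\pi_i,p_{r,i},a_{s,i}$.

From now on we pass to dense subgraphs freely, keeping $L,\mathcal X,\mathcal Y$ fixed. By (5), and since $b(r,s)\ne a_s$, the map $\varphi_r-\pi$ has rank $1$ or $2$. We may assume that the rank is the same for all $r$.

### Step 3. Rank one

For fixed $r$, all vectors $\widehat{b(r,s)}-\hat a_s$ are parallel. So all pairs $(a_s,b(r,s))$ have the same bisector, which passes through $p_r$. Let $\sigma_r$ be the reflection in it. Each line arises for at most two values of $r$.

Delete edges until every point that occurs as $a_s$ or $b(r,s)$ occurs in $\gg n$ edges, keeping the graph dense. The set of these points has bisector energy $\gg n^3$. By (A), a circle $\Gamma$ contains $\gg n$ of them.

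Thus for $\gg n^2$ edges, one of $a_s,b(r,s)$ lies on $\Gamma$ and the other lies on $\sigma_r(\Gamma)$. So $\gg n$ values of $r$ have $\gg n$ such edges, and for them $\sigma_r(\Gamma)$ contains $\gg n$ vertices.

Only $O(1)$ circles contain that many vertices. Hence two distinct reflections $\sigma_r$ map $\Gamma$ to the same circle. At most one reflection exchanges two distinct circles, so $\sigma_r(\Gamma)=\Gamma$. This gives a triple of $T$ that is special for $\Gamma$.

### Step 4. Rank two

By (5), $\varphi_rg_z-\pi$ has rank exactly $2$ for small $z$. Its image is therefore the kernel of $\ell_{p_r(z)}$ for a real-analytic function $p_r(z)$ with $p_r(0)=p_r$. Also by (5), we can define planar motions by
$$\widehat{a_s(t)}=\pi g_ty_s,\qquad \widehat{b_{rs}(t)}=\varphi_rg_ty_s.$$
Applying $\varphi_rg_z-\pi$ to $g_ty_s$ gives
$$|a_s(t)-p_r(z)|=|b_{rs}(t+z)-p_r(z)|.$$
Here the function $p_r$ depends only on $r$, and the function $a_s$ depends only on $s$.

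If $p_r(z)$ is constant, then $a_s(\mathbb R)$ lies on a circle centred at $p_r$. This happens for at most one $r$ for each $s$, and we discard these edges.

Lemma 5 now applies to every edge, with
$$b(r,s)-p_r=\omega_{rs}(a_s-p_r).\tag{7}$$
Part 1 of that lemma rules out a diagonalizable subgroup $g_t$. Two cases remain.

*Periodic case.* Suppose the first alternative of part 3 holds on a dense subgraph. Take an $s$ of degree $\gg n$ there. By (F1), the curve $a_s(\mathbb R)$ contains $\gg n$ distinct vertices $b(r,s)$, and we are done. Otherwise we can pass to a dense subgraph on which $\omega_{rs}$ depends only on $r$.

*Unipotent case.* Here $a_s(t)=a_s+tu_s$. This line contains at most one vertex other than $a_s$. So by (F1), only $O(n)$ edges have $b(r,s)$ on it. On the other edges, $\nu_r=p_r'(0)$ satisfies
$$\frac{\nu_r}{u_s}=\frac{\omega_{rs}}{1-\omega_{rs}},\qquad\text{and hence}\qquad\operatorname{Re}\frac{\nu_r}{u_s}=-\frac12.$$
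Pass to minimum degree $\gg n$.

If $\nu_r$ takes $O(1)$ values, restrict to the most frequent one. Then $\omega_{rs}$ depends only on $s$.

Otherwise, two indices with $\nu_r\neq\nu_{r'}$ have $\gg n$ common neighbours $s$. For these, $1/u_s$ lies on two distinct fixed lines, so $u_s$ is constant. After restricting to these $s$, the number $\omega_{rs}$ depends only on $r$.

### Step 5. Excluding the remaining cases

An unbounded family of parallel lines of nonzero slope cannot each contain $\gg n$ points of $P\times P$. Two of them would share three first coordinates, contradicting (F2). So in our setting, (B) always produces concurrent lines.

Suppose $\omega_{rs}=\omega_r$. By (7), $\gg n$ of the distinct lines
$$y=\omega_rx+(1-\omega_r)p_r$$
contain $\gg n$ points of $P\times P$. So $\gg n$ of them pass through some point $(x_0,y_0)$. If $x_0\ne y_0$, the corresponding points $p_r$ lie on the bisector of $x_0y_0$. If $x_0=y_0$, they all equal $x_0$. Both are impossible.

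Finally, suppose $\omega_{rs}=\omega_s$ in the unipotent case. Apply (B) to the distinct lines
$$y=(1-\omega_s)x+\omega_sa_s.$$
Concurrency at $(x_0,y_0)$ gives $|a_s-x_0|=|y_0-x_0|$ for $\gg n$ indices $s$. This is an affine equation in $\pi y_s$, so it holds throughout $\mathcal Y$. Then the whole line $a_s(\mathbb R)$ lies on a circle, a contradiction. This proves Theorem 3. ∎

## 5. Few distances force circles

For each vertex $a$, fix the outer unit normal $\mathbf n(a)$ of a supporting line that touches the polygon only at $a$. Put $\eta=\pi/12$. Call an ordered pair $(p,a)$ of distinct vertices *normal* if the angle between $a-p$ and $\mathbf n(a)$ is at most $\eta$.

Theorem 3 will control the pairs that are not normal. The next lemma controls the others.

**Lemma 8.** Let $U\subset P$ and $u=|U|$.

1. At most $\frac23u^2$ ordered pairs in $U$ are normal.
2. There are at most $\frac34u^2$ choices of $p\in P$ and $\{a,b\}\subset U$ such that $(p,a,b)$ is isosceles and both $(p,a)$ and $(p,b)$ are normal.

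*Proof.* Consider a triangle $xyz$ in $P$. If $(y,x)$ is normal, the angle at $x$ is at most $\pi/2+\eta$. If $(z,x)$ is also normal, that angle is at most $2\eta$. Since $\pi/2+5\eta<\pi$, at most four of the six ordered pairs in a triangle are normal. Averaging over triangles proves part 1, which is trivial for $u<3$.

Suppose a base $\{a,b\}$ is counted with two apexes in part 2. By (F1), its midpoint lies between them. So $(b,a)$ and $(a,b)$ are both normal. By the previous paragraph, such bases form a triangle-free graph. Mantel's theorem bounds their number by $u^2/4$. The total count is at most $\binom u2+u^2/4$. ∎

A *block* is a set $\{v_i,v_{i+1},\dots,v_j\}$, ordered by index.

**Lemma 9.** Let $I,J,K$ be disjoint blocks and let $J'\subset J$. The isosceles triples $(p,a,b)\in I\times J'\times K$ such that $|px|>|pa|$ for all $x\in J'$ later than $a$ form a monotone set. The same holds with "earlier" in place of "later".

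*Proof.* Take two such triples $(p,a,b)$ and $(p',a',b)$. If $a=a'$, then $p=p'$ by (F1).

If $a'$ is later than $a$, then $|pa'|>|pa|=|pb|$. The boundary arc from $a'$ to $b$ through $I$ crosses the bisector of $a'b$ only at $p'$. So $p$ lies strictly between $p'$ and $b$ on that arc. This fixes the order of $p,p'$ in a way that depends only on the cyclic order of the blocks. The other case is symmetric. ∎

For a circle $\Gamma$ with centre $O$ and a point $p\ne O$, let $\sigma_p$ be the reflection in the line $Op$. Define
$$\Delta(\Gamma)=\#\{(p,a):p\in P\setminus\{O\},\ a\in P\cap\Gamma,\ \sigma_p(a)\notin P\}.$$

**Proposition 10.** Suppose $\Sigma(P)\le(\frac12+o(1))n^2$. Along a subsequence there are distinct circles $\Gamma_1,\Gamma_2,\dots$ such that
$$|P\cap\Gamma_j|/n\to\mu_j,\qquad\sum_j\mu_j=1,$$
and $\Delta(\Gamma_j)=o(n^2)$ for every fixed $j$.

*Proof.* Choose circles $\Gamma_1,\Gamma_2,\dots$ successively, each containing as many vertices as possible among the circles not yet chosen. Choose limaçons $\Lambda_1,\Lambda_2,\dots$ in the same way. Along a diagonal subsequence, their proportions of vertices converge to limits $\mu_j$ and $\lambda_j$. By Lemma 4, $\sum_j(\mu_j+\lambda_j)\le1$.

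Fix a small $\varepsilon>0$ and any $k\geq1$ with $\sum_{j>k}(\mu_j+\lambda_j)<\varepsilon$. The *listed* curves are $\Gamma_j$, $\Lambda_j$ and the base circle of $\Lambda_j$, for $j\le k$. Let $C$ be the set of vertices on listed circles. Put $U=P\setminus C$, $c=|C|$ and $u=|U|$.

Call a vertex *exceptional* if it lies on two listed curves, or is the centre of a listed circle, or is the node of a listed limaçon. There are $O_k(1)$ exceptional vertices.

Partition $P$ into a bounded number of blocks, each of size at most $\varepsilon n/k$, so that $\mathbf n$ turns by at most $\eta$ across each block. A *part* is a block, or the intersection of a block with a listed circle. Call $(p,a)$ *tame* if some part contains $a$ and has all its later points, or all its earlier points, farther from $p$ than $a$ is.

Every pair that is not normal is tame. Indeed, suppose $a-p$ makes a counterclockwise angle in $(\eta,\pi/2]$ with $\mathbf n(a)$. For a later point $x$ of the same block, $x-a$ makes an angle in $[\pi/2,\pi/2+\eta]$ with $\mathbf n(a)$. So $(x-a)\cdot(a-p)>0$, and $|px|>|pa|$. The clockwise case is symmetric.

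**Discarding pairs.** We discard four kinds of pairs $(p,a)$. For large $n$, each kind has $O(\varepsilon n^2)$ members, with an absolute implied constant.

1. Pairs within one block, and pairs involving an exceptional vertex.

2. Pairs for which $a$ lies in a block $J$ and on a listed circle $\Gamma$, and the distance from $p$ is not strictly monotone along $J\cap\Gamma$. For nonexceptional $p$ and each of the at most $2k$ listed circles, this affects at most two blocks.

3. Pairs that extend to an isosceles triple $(p,a,b)$ with $a,b$ in one block. The bound follows from (F1).

4. Tame pairs that extend to an isosceles triple which meets three different blocks and is not special for any listed curve.

For the fourth kind, Lemma 9 covers the relevant triples by a bounded number $M$ of monotone sets. Apply Theorem 3 with $\delta=\varepsilon/M$. All but $\varepsilon n^2$ of the triples are special for curves with at least $\delta'n$ vertices. There are boundedly many such curves, so the unlisted ones together contain at most $(\varepsilon+o(1))n$ vertices. By (F1), they account for $O(\varepsilon^2n^2)$ triples.

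Group the remaining pairs $(p,a)$ into classes according to $p$ and $|pa|$. Then $\Sigma(P)$ is at least the number of classes. If $(p,a)$ is tame and $(p,b)$ is another member of its class, then $(p,a,b)$ is special for a listed curve. That curve is the only listed curve through $a$.

**Classes with a member $(p,a)$ such that $a\in C$.** This member is tame by the second discard. The only other possible member is $(p,\sigma_p(a))$, where the reflection refers to the listed circle through $a$. Each undiscarded pair counted by $\Delta(\Gamma_j)$ forms a class by itself. So for each $j\le k$, the number of these classes is at least
$$\tfrac12cn+\tfrac12\Delta(\Gamma_j)-O(\varepsilon n^2).$$

**The other classes.** Give a pair $(p,a)$ with $a\in U$ the weight

- $\frac12$ if $p\in C$;
- $\frac23$ if $p\in U$ and the pair is normal;
- $1$ otherwise.

By Lemma 8(1), the total weight of these classes is at least $\frac12cu+\frac79u^2-O(\varepsilon n^2)$.

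Consider a class with a member $(p,a)$ that is not normal. If it has a second member $(p,b)$, then $(p,a,b)$ is special for a listed limaçon. So $p\in C$, and $b$ is unique by Lemma 4. Hence such a class has weight at most $1$.

A class consisting of $m$ normal pairs has weight at most
$$\tfrac23m\le1+\tfrac13\binom m2,$$
since $(m-2)(m-3)\ge0$. By Lemma 8(2), the terms $\frac13\binom m2$ sum to at most $u^2/4$. So the number of these other classes is at least
$$\tfrac12cu+\tfrac79u^2-\tfrac14u^2-O(\varepsilon n^2)=\tfrac12nu+\tfrac1{36}u^2-O(\varepsilon n^2).$$

Adding the two counts gives
$$\Sigma(P)\ge\tfrac12n^2+\tfrac1{36}u^2+\tfrac12\Delta(\Gamma_j)-O(\varepsilon n^2).$$
Thus $u=O(\sqrt\varepsilon\,n)$ and $\Delta(\Gamma_j)=O(\varepsilon n^2)$. Also $c\le\sum_{j\le2k}|P\cap\Gamma_j|$, so $\sum_j\mu_j\ge1-O(\sqrt\varepsilon)$. Since $\varepsilon$ can be arbitrarily small and $k$ arbitrarily large, the proposition follows. ∎

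## 6. Proof of Theorem 2

Call two sets *close* if their symmetric difference has size $o(n)$.

**Lemma 11.** Let $\Gamma$ be a circle with centre $O$. Suppose $S=P\cap\Gamma$ has size $\gg n$ and $\Delta(\Gamma)=o(n^2)$. Then, along a subsequence, there is a regular $2m$-gon inscribed in $\Gamma$, with alternate vertex sets $K_1,K_2$, such that:

- $m\ge(\frac12-o(1))n$;
- all but $o(n)$ points of $P$ lie on the rays from $O$ through $K_1\cup K_2$;
- $S$ is close to $K_1$ or to $K_1\cup K_2$.

*Proof.* Identify $\Gamma$ with $\mathbb R/2\pi\mathbb Z$. Then $\sigma_p(x)=\theta_p-x$, where $\theta_p=2\arg(p-O)$. There is a set $P^*$ of $n-o(n)$ vertices for which $|\sigma_p(S)\setminus S|=o(n)$ uniformly.

Put $H_0=\{\theta_p-\theta_q:p,q\in P^*\}$. A line contains at most two vertices, so $|H_0|\ge(\frac12-o(1))n$.

Every $h$ in the $13$-fold sumset $13H_0$ satisfies $|(S+h)\setminus S|=o(n)$. Since $\sum_h|S\cap(S+h)|=|S|^2$, we get $|13H_0|\le2n$.

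Let $H$ be the group generated by $H_0$. If $H\ne11H_0$, choose elements of word lengths $0,3,6,9,12$. The translates of $H_0$ by these elements are disjoint subsets of $13H_0$, contradicting the size bound. So $H=11H_0$ is finite, of order $m$ with $(\frac12-o(1))n\le m\le2n$.

All the $\theta_p$ with $p\in P^*$ lie in one coset of $H$. Therefore $P^*$ lies on $2m$ equally spaced rays, which meet $\Gamma$ in two cosets $K_1,K_2$ of $H$. For $i=1,2$,
$$|S\cap K_i|\,|K_i\setminus S|\le\sum_{h\in H}|(S+h)\setminus S|=o(n^2).$$
So $S$ contains either $o(n)$ points of $K_i$ or all but $o(n)$ of them. The second possibility holds for at least one $i$, which we label $1$. ∎

To prove Theorem 2, it suffices to show that any sequence with $\Sigma(P)\le(\frac12+o(1))n^2$ has a subsequence that is close to model polygons.

Apply Proposition 10 and Lemma 11. Every positive $\mu_j$ is at least $\frac12$. If $\mu_1=1$, then $P$ is close to a regular polygon.

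Otherwise $\mu_1=\mu_2=\frac12$. Let $O_1,O_2$ be the centres of the two circles, and use the notation of Lemma 11 for $\Gamma_1$. Then $P\cap\Gamma_1$ is close to $K_1$, and $m=n/2+o(n)$. Also, $P\cap\Gamma_2$ is close to a regular polygon $R$ inscribed in $\Gamma_2$.

The point $O_1$ is interior to the convex hull of $P$, so each ray from it contains at most one vertex. Hence all but $o(n)$ vertices of $R$ lie on the rays through $K_2$, and they occupy all but $o(n)$ of these rays. In particular, $O_1$ is strictly inside $\Gamma_2$.

All but $o(n)$ sides of $R$ therefore subtend at $O_1$ a positive multiple of $2\pi/m$. The angles sum to $2\pi$, so at least three sides subtend the same oriented angle $2\pi/m$.

Rotate these three sides about $O_2$ onto a single side. If $O_1\ne O_2$, the three images of $O_1$ are distinct. They lie on a circle strictly inside $\Gamma_2$. By the inscribed angle theorem, they also lie on a circle through the endpoints of the side. This is impossible, so $O_1=O_2$.

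Thus $P$ is close to a set $Q$ on $2m$ equally spaced rays, with two alternating radii. Some three consecutive points of $Q$, the middle one on the smaller circle, belong to $P$. The middle point lies outside the triangle formed by $O_1$ and the other two. So the ratio of the radii is less than $1/\cos(\pi/m)$, and $Q$ is a model polygon. ∎

## 7. Proof of Theorem 1

**Lemma 12.** For large $N$, every model $N$-gon $Q$ satisfies $d_Q(p)\le N/2$ for all $p$, and $\Sigma(Q)\ge\binom N2$. Equality in the latter holds exactly in the cases listed in Theorem 1.

*Proof.* This is clear for odd $N$, so let $N$ be even and $\theta=2\pi/N$. Normalize a given vertex to be $q_0=1$, with the centre at $0$. Write $q_k=r_ke^{ik\theta}$, so that $r_k<2$. By reflection symmetry, it suffices to consider $q_1,\dots,q_{N/2}$.

The condition $\rho<1/\cos\theta$ implies that the outer normal of the side $q_kq_{k+1}$ has argument $\phi\in(k\theta,(k+1)\theta)$. Let $\mathbf t=ie^{i\phi}$ be the direction of that side. For $1\le k\le N/2-2$,
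$$\mathbf t\cdot(q_k+q_{k+1}-2q_0)>2\sin\phi-2\sin\theta>0.$$
So the distances from $q_0$ to $q_1,\dots,q_{N/2-1}$ increase strictly. Also $q_{N/2}$ is farther from $q_0$ than $q_{N/2-2}$ is. Hence $d_Q(q_0)=N/2$, unless
$$|q_0q_{N/2-1}|=|q_0q_{N/2}|,$$
in which case $d_Q(q_0)=N/2-1$.

This coincidence requires $q_{N/2}$ to have the strictly smaller radius. It therefore occurs at no vertex or at exactly $N/2$ vertices, which proves the inequality.

Return to the radii $1$ and $\rho$. The coincidence reads
$$(r+1)^2=r^2+\rho^2+2r\rho\cos\theta,$$
where $r=1$ if $4\mid N$ and $r=\rho$ otherwise. These are the equations in Theorem 1. Each has exactly one positive root, and evaluating at the endpoints shows that this root lies in $(1,1/\cos\theta)$. ∎

Suppose now that, for arbitrarily large $n$, some convex $n$-gon $P$ is not a model polygon and satisfies $\Sigma(P)\le\binom n2$. By Theorem 2, $P$ is close to a model $N$-gon $Q$. Put
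$$Z=P\setminus Q,\qquad k=|Z|,\qquad h=|Q\setminus P|.$$
Then $n=N-h+k$ and $1\le h+k=o(N)$. Place the centre of $Q$ at $0$ and one of its vertices on the positive real axis. The centre is interior to the convex hull of $P$, so $0\notin Z$.

**Claim.** For each $x\in Z$, at most $176$ pairs $(p,q)\in Q^2$ satisfy $|px|=|pq|$.

Fix $r=|p|$ and $s=|q|$, which can be done in at most four ways.

If $|x|=s$, then $x$ is $q$ or the reflection of $q$ in the line $0p$. Both belong to $Q$, so there are no such pairs.

If $|x|\ne s$, the roots of unity $u=r/p$ and $v=rq/(sp)$ satisfy
$$r(xu+\bar xu^{-1})-rs(v+v^{-1})+s^2-|x|^2=0.$$
The left side cannot vanish identically under a substitution as in (C). If exactly one exponent is zero, a nonconstant term survives. If neither is zero, the constant term survives. The Newton polygon has area $2$, so (C) gives at most $44$ solutions. This proves the claim.

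We now compare $\Sigma(P)$ with $\Sigma(Q)$.

- The $h$ deleted vertices contribute at most $hN/2$ to $\Sigma(Q)$.

- By reflection symmetry, a vertex $p\in P\cap Q$ loses a distance only if its antipode is deleted or two deleted vertices are equidistant from it. By (F1), the total loss is at most $h+2\binom h2=h^2$.

- Consider the $k(N-h)$ pairs $(p,x)\in(P\cap Q)\times Z$. By the claim, at most $176k$ of them repeat a distance from $p$ in $Q$. By (F1), there are at most $k^2$ coincidences $|px|=|px'|$ with distinct $x,x'\in Z$. So the vertices of $P\cap Q$ gain at least $k(N-h)-176k-k^2$ distances in total.

- A circle centred at $x\in Z$ meets $Q$ in at most four points. So $d_P(x)\ge(N-h)/4$.

Together with Lemma 12, these estimates give
$$\Sigma(P)\ge\binom N2-\frac12hN+\frac54kN-o(N)(h+k).$$
On the other hand,
$$\binom n2=\binom N2+(k-h)N+o(N)(h+k).$$
Subtracting,
$$\Sigma(P)-\binom n2\ge\frac12hN+\frac14kN-o(N)(h+k)>0,$$
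a contradiction.

So for large $n$, every convex $n$-gon with $\Sigma(P)\le\binom n2$ is a model polygon. Lemma 12 gives the inequality and its equality cases. Finally, some vertex has $d_P(p)\ge\lceil(n-1)/2\rceil=\lfloor n/2\rfloor$. ∎
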